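# Negative inflation beyond the Li–Usher bound, and the symplectic Nakai–Moishezon criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Usher showed that a symplectic form on a four-manifold can be inflated along a symplectic surface of negative square, up to a bound proportional to the area of the surface. We enlarge this bound on every closed symplectic four-manifold, subject only to the necessary condition imposed by exceptional spheres. For holomorphic curves in Kähler surfaces we determine the exact range. We also answer both questions of Li and Usher affirmatively, and show that ball packings of minimal non-ruled Kähler surfaces are obstructed only by volume.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic four-manifold with canonical class $K$, and put $V=[\omega]^2$. We identify homology and cohomology by Poincaré duality. Let $\mathcal E$ be the set of classes of embedded symplectic spheres of square $-1$.

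Call $\alpha\in H^2(M;\mathbb R)$ **attainable** if it contains a symplectic form joined to $\omega$ by a path of symplectic forms. An attainable class has positive square and is positive on $\mathcal E$.

Let $C\subset M$ be a connected embedded symplectic surface with class $e$, square $-k<0$ and area $a$. Put $h=k+1$ if $C$ is a sphere and $k$ is odd, and $h=k$ otherwise. For $t\ge0$, the class $[\omega]+te$ has positive square exactly when
$$t<t_{\rm vol}:=\frac{a+\sqrt{a^2+kV}}{k}.$$

### Previous results

Li and Usher [LU, Theorem 1.1] proved that $[\omega]+te$ contains a symplectic form for $0\le t<2a/h$. They observed that no better bound depends only on $a$, $k$ and the genus. They asked two questions about Kähler surfaces.

* [LU, Question 1.3]: Is every class in the positive cone of $H^{1,1}$ that is positive on the (possibly reducible) $(-1)$-spheres symplectic?
* [LU, Question 1.4]: Suppose some class in that cone is negative on given curves, none a $(-1)$-sphere. Is some such class symplectic?

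When $b^+=1$, the symplectic cone was determined by Li and Liu [LL]. When $b^+>1$, it is known for special families. These include tori, K3 surfaces and their blow-ups [Li, LMS, EV, LiN], and many elliptic surfaces [DL]. The later inflation results [Bu, MO] keep the curves symplectic, which for $C$ forces $t<a/k$.

To my knowledge, $2a/h$ has remained the best general bound, and both questions have remained open for surfaces of general type with $p_g>0$.

### New results

For an $\omega$-compatible almost complex structure $J$, a *positive $J$-cycle* is a closed current that is a positive superposition of $J$-complex lines (see §2). Define
$$v(J)=\inf\left\{\frac{([\omega]\cdot T)^2}{T\cdot T}\;:\;T\text{ a positive $J$-cycle},\ T\cdot T>0\right\}.$$
Lemma 2.1 shows that $0<v(J)\le V$, with an explicit lower bound. It also shows that $v(J)=V$ if $J$ is integrable or $b^+=1$.

**Theorem A.** *Let $(M,\omega)$ and $C$ be as above. Let $J$ be any compatible almost complex structure for which $C$ is holomorphic, and put*
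$$t_*=\max_{0\le s\le 2/h}\Big(as+\sqrt{v(J)\,(2s-ks^2)}\Big).$$
*For $0\le t<t_*$, the class $[\omega]+te$ is attainable if and only if it is positive on $\mathcal E$. This positivity is automatic if $C$ has positive genus or if $t<2a/h$.*

Such a $J$ always exists. An elementary computation gives
$$t_*=\frac{a+\sqrt{a^2+k\,v(J)}}{k}\quad(h=k),\qquad t_*\ge\frac{2\big(a+\sqrt{v(J)}\big)}{k+1}\quad(h=k+1).$$
So $t_*>2a/h$ in every case, and Theorem A contains the Li–Usher theorem. If $h=k$ and $v(J)=V$, then $t_*=t_{\rm vol}$.

**Theorem B.** *Let $(M,\omega,J)$ be a compact Kähler surface. Let $\alpha\in H^{1,1}(M;\mathbb R)$ satisfy $\alpha^2>0$ and $\alpha\cdot[\omega]>0$. Then $\alpha$ is attainable if and only if it is positive on $\mathcal E$.*

*In particular, for a holomorphic curve $C$ as above and $t\ge0$, the class $[\omega]+te$ is attainable if and only if $t<t_{\rm vol}$ and it is positive on $\mathcal E$. If $C$ has positive genus or $\mathcal E=\emptyset$, the exact range is $[0,t_{\rm vol})$.*

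Every class in $\mathcal E$ is represented by a possibly reducible holomorphic sphere, so this answers Question 1.3. The gain over $2a/h$ is unbounded, since $t_{\rm vol}>\sqrt{V/k}$ however small $a$ is. On the rigid Kharlamov–Kulikov surface studied in [LU], which has no rational curves, every $(1,1)$-class of positive square is therefore symplectic.

**Corollary C.** *Let $J$ be $\omega$-tame. Let $C_1,\dots,C_n$ be distinct irreducible $J$-curves, possibly singular, with negative definite intersection matrix. Suppose none is an embedded sphere of square $-1$. Define $Z=\sum z_i[C_i]$ by $([\omega]+Z)\cdot C_i=0$ for all $i$. Then there is $\varepsilon>0$ such that $[\omega]+tZ$ is attainable for $0\le t<1+\varepsilon$.*

For $t>1$ these classes are negative on every $C_i$. The configurations in Question 1.4 are negative definite by [LU, Lemma 4.5], so this answers that question.

**Corollary D.** *Let $(M,\omega)$ be a compact Kähler surface with $K$ nef. Closed balls of capacities $c_1,\dots,c_n$ embed symplectically and disjointly in $(M,\omega)$ if and only if $\sum c_i^2<V$.*

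Here a ball of radius $r$ has capacity $\pi r^2$. Corollary D was known for $b^+=1$ [Bi, LL] and for tori and K3 surfaces [LMS, EV].

I do not claim that $t_*$ is optimal on non-Kähler manifolds with $b^+>1$.

### Method and credit

By Sullivan's duality [Su], a class with no form taming $J$ is obstructed by a positive cycle. We show that for generic $J$, after discarding exceptional spheres, that cycle has nonnegative square. We then let the generic structure tend to the given one. This makes rigorous the motivation for Question 1.3 given in [LU]. Removing curves by a perturbation was used, within integrable structures, in [LMS, EV].

The main analytic ideas in §3 are those of OpenAI's work on Donaldson's tamed-to-compatible question [O]. That paper proves an angular estimate from a regularized intersection pairing, and deduces that the positive-density part of a current is closed. We reprove what we need, show that *functions of the density* preserve closedness, and extract holomorphic curves. A Siu-type decomposition on tamed four-manifolds also appears in [TWZZ, Appendix B]. We assume no result from either paper.

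## 2. Preliminaries

An *irreducible $J$-curve* of genus $g$ is the image of a somewhere injective $J$-holomorphic map from a closed connected Riemann surface of genus $g$. We use the following standard facts [W].

**(F1)** An irreducible curve $D$ has finitely many singular points. It satisfies $D^2+K\cdot D\ge2g-2$, with equality exactly when it is embedded. Distinct irreducible curves meet in finitely many points and have nonnegative intersection number.

**(F2)** For generic tame $J$, every irreducible curve satisfies $g-1-K\cdot D\ge0$. If $J$ is generic among structures fixed on a closed set, this holds for all curves not contained in that set.

**(F3)** The set $\mathcal E$ is invariant under deformation of $\omega$. For generic tame $J$, each class in $\mathcal E$ is represented by an embedded $J$-sphere. For every tame $J$, it is represented by a connected union of genus zero $J$-curves with positive multiplicities.

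Call an $\omega$-tame $J$ **regular** if every irreducible $J$-curve of negative square is an embedded sphere of square $-1$. By (F1) and (F2), for generic $J$ we have $D^2\ge g-1$, with equality only for embedded curves. Hence regular structures are $C^\infty$-dense among tame ones.

We also use two theorems of geometric measure theory.

**(G1)** A varifold with locally bounded first variation and almost everywhere positive density is rectifiable (Allard; see [Si, Theorem 42.4]).

**(G2)** In a closed almost complex four-manifold, a closed integer rectifiable 2-current whose tangent planes are positively oriented complex lines is a finite sum of irreducible $J$-curves [RT, Theorem I.1]. The local compatibility hypothesis of that theorem always holds in dimension four [Le].

### Positive cycles

Fix a metric, and let $G\to M$ be the bundle of oriented 2-planes, viewed as unit simple bivectors. Let $G_J\subset G$ consist of the positively oriented complex lines. A **positive $J$-cycle** is a current
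$$T(\phi)=\int_{G_J}\phi(\xi)\,d\nu(x,\xi)$$
that vanishes on exact forms, where $\nu$ is a finite positive measure. This notion does not depend on the metric. We write $\mu$ or $\mu_T$ for the projection of $\nu$ to $M$. Products such as $T\cdot T'$ and $T^2$ are products of homology classes.

If $\omega$ tames $J$, then $[\omega]\cdot T$ is comparable to the mass of $\nu$. Weak compactness of measures on $G$ therefore gives the following.

**Compactness.** Let $J_n\to J$ uniformly, with $J$ tame. Let $T_n$ be positive $J_n$-cycles with $[\omega]\cdot T_n$ bounded. Then a subsequence of the measures $\nu_n$ converges weakly to a measure defining a positive $J$-cycle $T$, and along it $[T_n]\to[T]$.

If the metric is $J$-Hermitian with fundamental form $\varphi$, the self-dual and anti-self-dual parts of any $\xi\in G_J$ satisfy
$$\xi^+=\varphi/2,\qquad|\xi^+|^2=|\xi^-|^2=1/2.\tag{1}$$

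**Lemma 2.1.** *Let $J$ be compatible, and use the metric $\omega(\cdot,J\cdot)$. Complete $\psi_0=\omega/\sqrt V$ to an $L^2$-orthonormal basis $\psi_0,\dots,\psi_m$ of the harmonic self-dual forms. Put $\kappa=\frac14\max_M\sum_{i\ge1}\langle\psi_i,\omega\rangle^2$. Then*
$$\frac{V}{1+\kappa V}\le v(J)\le V.$$
*Moreover, $\kappa=0$ if $J$ is integrable or $b^+=1$.*

*Proof.* By (1), $T(\psi_i)=\frac12\int\langle\psi_i,\omega\rangle\,d\mu$ and $\mu(M)=[\omega]\cdot T$. Hodge theory and Cauchy–Schwarz give
$$T^2\le\sum_{i\ge0}T(\psi_i)^2\le(V^{-1}+\kappa)([\omega]\cdot T)^2.$$
For the upper bound, use the positive cycle $\phi\mapsto\int\phi\wedge\omega$, whose class is $[\omega]$.

If $b^+=1$, then $m=0$. In the Kähler case the $\psi_i$ with $i\ge1$ are real parts of holomorphic 2-forms, so they are pointwise orthogonal to $\omega$. ∎

## 3. The structure of positive cycles

**Theorem 3.1.** *Every positive cycle on a closed almost complex four-manifold has a decomposition*
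$$T=R+\sum_i c_iD_i,\qquad c_i>0,$$
*convergent in mass, where the $D_i$ are at most countably many distinct irreducible curves. The remainder $R$ is a positive cycle with $R^2\ge0$. For every irreducible curve $D$, we have $\mu_R(D)=0$ and $R\cdot D\ge0$.*

*Proof.* Fix a Hermitian metric with fundamental form $\varphi$ and distance function $\rho$. The letter $A$ denotes positive constants independent of the scale $r$ and of points of $M$. At $(y,\eta)\in G_J$, the symbols $\top$ and $\perp$ denote components tangent and normal to $\eta$.

**Step 1: monotonicity.** Let $X$ be a vector field with flow $\Phi_s$, and let $\eta\in G_J$. Wirtinger's inequality $\varphi(\Phi_{s*}\eta)\le|\Phi_{s*}\eta|$ is an equality at $s=0$. The derivatives at $s=0$ therefore agree, which says $(L_X\varphi)(\eta)=\operatorname{div}_\eta X$. Since $T$ is closed, Cartan's formula gives
$$\Big|\int\operatorname{div}_\eta X\,d\nu\Big|=\Big|\int d\varphi(X\wedge\eta)\,d\nu\Big|\le A\int|X^\perp|\,d\nu.\tag{2}$$

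So $\nu$ is a 2-varifold with bounded mean curvature. The monotonicity formula [Si, §§17, 40] applies in geodesic balls, because $\operatorname{Hess}(\rho^2/2)$ differs from the metric by $O(\rho^2)$. It shows that the density
$$\theta(x)=\theta_T(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\pi r^2}$$
exists everywhere. It also gives, with $\rho=\rho(x,\cdot)$ and a fixed $r_0>0$,
$$\mu(B_r(x))\le Ar^2,\qquad\int_{B_{r_0}(x)}\rho^{-2}|\nabla^\perp\rho|^2\,d\nu\le A.\tag{3}$$

**Step 2: the intersection pairing.** For nearby $x,y$, let $\Pi$ be parallel transport from $y$ to $x$. By [BGV, Theorems 2.26 and 2.30], the heat kernel on 2-forms at time $r^2$ is
$$H_r(x,y)=r^{-4}e^{-\rho^2/4r^2}\big(q(x,y)\Pi+O(r^2)\big)+O(r).$$
Here $q\ge0$ is a smooth function supported near the diagonal and positive on it.

Let $T'$ be another positive cycle, with measures $\nu',\mu'$. The distributional form $\int(*\eta)\delta_y\,d\nu'(y,\eta)$ is closed and represents $[T']$. Heat flow smooths it and preserves its class. Hence
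$$T\cdot T'=\iint\langle\xi,H_r(x,y)\,{*\eta}\rangle\,d\nu(x,\xi)\,d\nu'(y,\eta).$$
By (1),
$$\langle\xi,*\Pi\eta\rangle=\tfrac12|\xi-\Pi\eta|^2-\tfrac14|\varphi_x-\Pi\varphi_y|^2\ge\tfrac12|\xi-\Pi\eta|^2-A\rho^2.$$
Since $(\rho^2+r^2)e^{-\rho^2/4r^2}\le Ar^2e^{-\rho^2/8r^2}$, we obtain for small $r$
$$T\cdot T'\ge\frac1{Ar^4}\iint_{\rho<r}|\xi-\Pi\eta|^2\,d\nu\,d\nu'-A\int Q_r\,d\mu-Ar,$$
where $Q_r(x)=r^{-2}\int e^{-\rho(x,y)^2/8r^2}d\mu'(y)$.

By Step 1, $Q_r$ is uniformly bounded and tends pointwise to $8\pi\theta_{T'}$. Dropping the first term on the right and letting $r\to0$ gives
$$T\cdot T'\ge-A\int\theta_{T'}\,d\mu_T.\tag{4}$$
Keeping that term and taking $T'=T$ gives
$$\iint_{\rho<r}|\xi-\Pi\eta|^2\,d\nu\,d\nu\le Ar^4.\tag{5}$$

**Step 3: functions of the density preserve closedness.** Choose a smooth $\chi\ge0$ supported in $[0,1)$ and constant near $0$, with $\int_{\mathbb R^2}\chi(|z|)\,dz=1$. Put
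$$f_r(x)=r^{-2}\int\chi(\rho(x,y)/r)\,d\mu(y).$$
For small $r$ these functions are smooth and uniformly bounded, and $f_r\to\theta$ pointwise. We claim that
$$\int\big|\,df_r|_\xi\,\big|\,d\nu(x,\xi)\longrightarrow0.\tag{6}$$

Fix $(x,\xi)$ and a unit vector $u$ in the plane $\xi$. Extend $u$ to a vector field $X$ by parallel transport along geodesics from $x$. Then $|\nabla X|\le A\rho$. At $(y,\eta)$ we have
$$|X^\perp|=|u\wedge\Pi\eta|\le|\xi-\Pi\eta|,$$
because $u\wedge\xi=0$. The first variation of distance gives
$$df_r(u)=-r^{-3}\int\chi'(\rho/r)\big(\langle X^\top,\nabla\rho\rangle+\langle X^\perp,\nabla^\perp\rho\rangle\big)\,d\nu(y,\eta).$$
Applying (2) to $\chi(\rho/r)X$ bounds the tangential term by $Ar^{-2}\int_{B_r(x)}(|X^\perp|+\rho)\,d\nu$. Therefore
$$|df_r(u)|\le Ar^{-3}\int_{B_r(x)}|\xi-\Pi\eta|\,\big(|\nabla^\perp\rho|+r\big)\,d\nu(y,\eta)+Ar.$$

Integrate over $(x,\xi)$, and use Cauchy–Schwarz and (5). The integral in (6) is at most
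$$A\left(\int_M\Big[r^{-2}\int_{B_r(x)}\big(|\nabla^\perp\rho|^2+r^2\big)\,d\nu\Big]d\mu(x)\right)^{1/2}+Ar.$$
The bracket is at most $\int_{B_r(x)}\rho^{-2}|\nabla^\perp\rho|^2d\nu+Ar^2$. By (3), this is uniformly bounded and tends to zero for every $x$. Dominated convergence proves (6).

For a smooth function $F$ on $\mathbb R$ and a 1-form $\lambda$, closedness of $T$ gives
$$T\big(F(f_r)\,d\lambda\big)=-T\big(F'(f_r)\,df_r\wedge\lambda\big).$$
The right side tends to zero by (6). So $F(\theta)T$ is closed. The same then holds when $F$ is a bounded pointwise limit of smooth functions.

**Step 4: extracting curves.** By Step 3, for each $\delta>0$ the currents
$$S_\delta=\mathbf 1_{\{\theta\ge\delta\}}\theta^{-1}T,\qquad\mathbf 1_{\{\theta\ge\delta\}}T,\qquad R=\mathbf 1_{\{\theta=0\}}T$$
are positive cycles.

By differentiation of Radon measures, $S_\delta$ has density $1$ almost everywhere for its own measure. Its varifold has bounded first variation by Step 1. By (G1), applied after embedding $M$ isometrically in Euclidean space, this varifold is rectifiable with multiplicity one. Its tangent planes are complex lines, and $S_\delta$ orients them positively. By (G2), $S_\delta$ is a finite sum of irreducible curves.

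The current $\theta S_\delta=\mathbf 1_{\{\theta\ge\delta\}}T$ is closed. So $\theta$ has zero distributional derivative along each of these curves, away from the finitely many singular and intersection points. It is therefore almost everywhere constant on each curve. Letting $\delta\downarrow0$ gives $T=R+\sum c_iD_i$, with convergence in mass.

**Step 5: the remainder.** We have $\theta_R\le\theta=0$ almost everywhere for $\mu_R$. So (4) gives $R^2\ge0$.

An irreducible curve $D$ has finite $\mathcal H^2$-measure, and $\mu$ has zero density on $D\cap\{\theta=0\}$. The density comparison theorem [Si, Theorem 3.2] gives $\mu_R(D)=0$. The density of the current $D$ vanishes off $D$, so (4) gives $R\cdot D\ge0$. ∎

## 4. A criterion for attainability

**Proposition 4.1.** *Let $J$ be regular, and let $\alpha$ be positive on $\mathcal E$. If $\alpha$ contains no closed form taming $J$, then there is a positive $J$-cycle $N$ with*
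$$[\omega]\cdot N=1,\qquad N^2\ge0,\qquad\alpha\cdot N\le0.\tag{7}$$

*Proof.* View 2-forms as continuous functions on $G_J$. The affine space of closed forms in $\alpha$ misses the open convex cone of strictly positive functions. By Hahn–Banach, there is a nonzero positive measure on $G_J$ that is nonpositive on this affine space. Being bounded above there, it vanishes on exact forms. So it defines a nonzero positive cycle $T$ with $\alpha\cdot T\le0$.

Decompose $T$ by Theorem 3.1, and put
$$N=R+\sum_{D_i^2\ge0}c_iD_i.$$
Theorem 3.1 and (F1) give $N^2\ge0$. By regularity, the omitted curves have classes in $\mathcal E$. Hence $\alpha\cdot N\le\alpha\cdot T\le0$. Also $N\ne0$, since otherwise $\alpha\cdot T>0$. Rescale $N$. ∎

If $\alpha$ does contain a closed form taming $J$, then $\alpha$ is attainable. Indeed, every form on the segment from that form to $\omega$ tames $J$, and so is symplectic.

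**Theorem 4.2.** *Let $J$ be any $\omega$-tame structure. Suppose $\alpha$ is positive on $\mathcal E$ and on every nonzero positive $J$-cycle of nonnegative square. Then, for every regular $J'$ sufficiently $C^0$-close to $J$, the class $\alpha$ contains a closed form taming $J'$. In particular, $\alpha$ is attainable.*

*Proof.* Otherwise there are regular $J_n\to J$ and positive $J_n$-cycles satisfying (7). By compactness, some positive $J$-cycle satisfies (7). This contradicts the hypothesis. ∎

**Proof of Theorem B.** Necessity follows from (F3).

For sufficiency, let $T\ne0$ be a positive $J$-cycle with $T^2\ge0$. It vanishes on forms of types $(2,0)$ and $(0,2)$, so $[T]\in H^{1,1}(M;\mathbb R)$. By the Hodge index theorem this space has signature $(1,h^{1,1}-1)$. Since $[\omega]\cdot T>0$, the class $[T]$ is a nonzero element of the closed forward light cone. The class $\alpha$ lies in the open forward cone, so $\alpha\cdot T>0$. Theorem 4.2 now applies.

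For the statements about $C$, take $\alpha=[\omega]+te$. If $C$ has positive genus, it is not among the genus zero curves in (F3). Then (F1) gives $e\cdot E\ge0$ for all $E\in\mathcal E$. ∎

## 5. Proof of Theorem A

Without the Hodge index theorem we need more information about the limit cycle. If it contains $C$ with coefficient $c$, positivity of intersections gives only $e\cdot T\ge-kc$. We choose the approximating structures so that $k$ is replaced by a number close to $h/2$.

The model is a ruled surface, as in [LU, §2]. The dimension count below is classical; compare [LN].

Let $\pi:L\to C$ be a holomorphic line bundle of degree $-k$. For $\beta\in\Omega^{0,1}(C,L)$, give $W=L\oplus\mathbb C$ the holomorphic structure
$$\bar\partial(w,u)=(\bar\partial w+u\beta,\ \bar\partial u).$$
This is the extension $0\to L\to W\to\mathcal O\to0$ with class $[\beta]\in H^1(L)$. Let $\pi:Y\to C$ be the bundle of lines in $W$, and let $S=\mathbb P(L)\subset Y$.

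**Lemma 5.1.** *For generic $[\beta]$ and any rational $b>h/2$, the surface $Y$ has a Kähler form $\Omega$ with area $1$ on the fibres and area $b$ on $S$.*

*Proof.* A line subbundle $L'\subset W$ defines a section of square $-k-2\deg L'$. In particular $S^2=k$.

Any $L'\ne L$ maps nontrivially to $\mathcal O$. So $L'\cong\mathcal O(-D)$ for an effective divisor $D$ of degree $d\ge0$, and its section has square $2d-k$. The existence of this lift of $\mathcal O(-D)$ to $W$ means that
$$[\beta]\in\ker\big(H^1(L)\to H^1(L(D))\big).$$
This kernel is the image of the $d$-dimensional space $H^0(L(D)|_D)$. As $D$ varies in $\operatorname{Sym}^dC$, the kernels sweep out a set of dimension at most $2d$.

Since $h^1(L)=k+g-1$, where $g$ is the genus of $C$, a generic $[\beta]$ allows only $2d-k\ge g-1$. All squares of sections are congruent to $k$ modulo $2$. Hence a section $S_0$ of minimal square has $S_0^2\ge k-h$.

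Let $F$ be the fibre class, and put $B=S+(b-k)F$. Then
$$B\cdot F=1,\quad B\cdot S=b,\quad B^2=2b-k>0,\quad B\cdot S_0=b-\tfrac12(k-S_0^2)>0.$$
On a ruled surface, a rational class with $B\cdot F$, $B^2$ and $B\cdot S_0$ positive is ample [H, V.2.20–2.21]. So $B$ is a Kähler class. ∎

**Lemma 5.2.** *Let $C$ and $J$ be as in Theorem A, and let $b>h/2$ be rational. There are regular structures $J_n\to J$, converging uniformly, with the following property. If $T$ is a subsequential limit of positive $J_n$-cycles, and $c\ge0$ is the coefficient of $C$ in its decomposition, then*
$$e\cdot T\ge-bc.$$

*Proof.* Let $L=TC^\perp$ be the complex normal bundle, with any holomorphic structure. Use the exponential map to identify a neighbourhood of its zero section with a neighbourhood of $C$. The complex structure $I_0$ of the total space of $L$ agrees with $J$ on $TM|_C$.

Take $Y$ and $\Omega$ from Lemma 5.1. Regard $\sigma=\Omega|_S$ as an area form on $C$, of total area $b$. For $\lambda>0$, define open embeddings
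$$m_\lambda:L\to Y,\qquad w\mapsto[w:\lambda].$$
The pulled-back complex structure $I_\lambda$ is that of the affine bundle whose holomorphic sections solve $\bar\partial w+\lambda\beta=0$. So $I_\lambda\to I_0$ uniformly on compact sets as $\lambda\to0$.

The complement in $Y$ of the smooth section $\{[0:1]\}$ deformation retracts onto $S$. On this complement we can therefore write
$$\Omega-\pi^*\sigma=d\gamma,\qquad\gamma|_S=0.$$
Off the zero section of $L$, the family $m_\lambda$ extends smoothly to $\lambda=0$, and $m_0$ maps into $S$. Hence $m_\lambda^*\gamma\to0$ locally uniformly there.

Given $\varepsilon>0$, choose a tubular neighbourhood $U$ of $C$, of radius less than $\varepsilon$, on which $|I_0-J|<\varepsilon$. Choose $\chi:M\to[0,1]$ compactly supported in $U$ and equal to $1$ near $C$. Put
$$\tau=\chi\,(m_\lambda^*\Omega-\pi^*\sigma)+d\chi\wedge m_\lambda^*\gamma.$$
Transported to $Y$ by $m_\lambda$, this form equals $\Omega-\pi^*\sigma-d((1-\chi)\gamma)$. So $\tau$ is closed and has integral $1$ on each fibre. It is thus a Thom form, and its extension by zero to $M$ represents $e$.

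Take $\lambda$ so small that $|I_\lambda-J|<2\varepsilon$ on $U$ and $|d\chi\wedge m_\lambda^*\gamma|<\varepsilon$. Interpolating with a cutoff gives an almost complex structure $J'$ that equals $I_\lambda$ on $\operatorname{supp}\chi$, equals $J$ outside $U$, and satisfies $\|J'-J\|_{C^0}=O(\varepsilon)$. It is $\omega$-tame for small $\varepsilon$.

Since $m_\lambda^*\Omega$ is positive on $I_\lambda$-complex lines,
$$(\tau+\chi\,\pi^*\sigma)(\xi)>-\varepsilon\qquad\text{for all }\xi\in G_{J'}.$$
This is an open condition on $J'$, so we may perturb $J'$ to be regular. Doing this for a sequence $\varepsilon_n\to0$ defines $J_n$ and $\chi_n$.

Let $T_n$ be positive $J_n$-cycles with $\nu_n\to\nu$ along a subsequence. Fix a cutoff $\zeta:M\to[0,1]$ supported in the original tubular neighbourhood and equal to $1$ near $C$. For large $n$ we have $\chi_n\le\zeta$, so
$$e\cdot T_n\ge-\int\zeta\,|\pi^*\sigma(\xi)|\,d\nu_n-\varepsilon_n\nu_n(G).$$
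Let $n\to\infty$, and then let $\zeta\downarrow\mathbf 1_C$. At points of $C$, the form $\pi^*\sigma$ is nonnegative on $J$-complex lines. Also $\mathbf 1_CT=cC$ by Theorem 3.1. Therefore
$$e\cdot T\ge-(\mathbf 1_CT)(\pi^*\sigma)=-bc.\qquad∎$$

**Proof of Theorem A.** Necessity follows from (F3), and the case $t=0$ is trivial.

Let $0<t<t_*$, and suppose $\alpha=[\omega]+te$ is positive on $\mathcal E$ but not attainable. By continuity, choose $s\in(0,2/h)$ with
$$t<as+\sqrt{v(J)(2s-ks^2)}.\tag{8}$$
Choose a rational $b$ with $h/2<b<1/s$, and take $J_n$ from Lemma 5.2.

Proposition 4.1 gives positive $J_n$-cycles satisfying (7). A subsequential limit $T$ also satisfies (7). Put $x=-e\cdot T$. The inequality $\alpha\cdot T\le0$ says that $x\ge1/t$.

By Lemma 5.2, the coefficient of $C$ in $T$ is at least $x/b>sx$. So $T'=T-sxC$ is again a positive $J$-cycle. It satisfies
$$[\omega]\cdot T'=1-sxa,\qquad(T')^2=T^2+x^2(2s-ks^2)\ge x^2(2s-ks^2)>0.$$
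The definition of $v(J)$ gives $1-sxa\ge x\sqrt{v(J)(2s-ks^2)}$. Hence
$$t\ge\frac1x\ge as+\sqrt{v(J)(2s-ks^2)},$$
which contradicts (8).

It remains to prove the last assertion of the theorem. If $C$ has positive genus, then $e\cdot E\ge0$ for all $E\in\mathcal E$ by (F1) and (F3).

In general, suppose $E\in\mathcal E$ has $x=-e\cdot E>0$. For any rational $b>h/2$, take $J_n$ from Lemma 5.2, represent $E$ by positive $J_n$-cycles using (F3), and pass to a limit. The limit contains $C$ with coefficient at least $x/b$, so $[\omega]\cdot E\ge ax/b$. Letting $b\downarrow h/2$ gives
$$([\omega]+te)\cdot E\ge x\,(2a/h-t),$$
which is positive for $t<2a/h$. ∎

## 6. Proofs of the corollaries

**Proof of Corollary C.** The inverse of a negative definite symmetric matrix with nonnegative off-diagonal entries has nonpositive entries [LU, Proposition 4.7]. So all $z_i\ge0$. Also $K\cdot C_i\ge0$ by (F1), because $C_i^2<0$ and $C_i$ is not an embedded $(-1)$-sphere.

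Put $P=[\omega]+Z$. By Theorem 3.1, a nonzero positive $J$-cycle can be written $T=T'+\sum c_iC_i$, where $c_i\ge0$ and $T'$ is a positive cycle with $T'\cdot C_i\ge0$ for all $i$. Then
$$P\cdot T=P\cdot T'\ge[\omega]\cdot T'.$$
So $P\cdot T>0$ unless $T'=0$. In that case $T^2<0$ and $K\cdot T\ge0$.

Thus $P$ is positive on nonzero positive cycles of nonnegative square. It is also positive on $\mathcal E$, since each $E\in\mathcal E$ is the class of a positive cycle and has $K\cdot E=-1$. The same holds for $(1-t)[\omega]+tP$ when $0\le t\le1$. These classes are attainable by Theorem 4.2, and attainability is an open condition. ∎

**Proof of Corollary D.** Necessity is the volume inequality.

For sufficiency we use the following criterion of McDuff and Polterovich [MP, §2.1]. Let $\tilde\omega$ be the form obtained by blowing up $n$ small balls, with exceptional spheres $E_i$. Suppose $\tilde\omega$ starts a path of symplectic forms in classes $[\omega]-\sum c_i(s)E_i$, $0\le s\le1$, for which the $E_i$ remain symplectic. Then balls of capacities $c_i(1)$ embed disjointly in $(M,\omega)$.

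Choose $n$ distinct points. We may assume that $\omega$ is flat near them, after a change within its Kähler class and an application of Moser's theorem. Blowing up small round balls then gives a Kähler form $\tilde\omega$ on the complex blow-up $p:\tilde M\to M$.

The only exceptional classes of $\tilde M$ are the $E_i$. Indeed, by (F3) any other exceptional class $E$ would be effective and satisfy $E\cdot E_i\ge0$ for all $i$. Since $K$ is nef, this would give
$$-1=K_{\tilde M}\cdot E=p^*K\cdot E+\sum E_i\cdot E\ge0.$$

The $(1,1)$-class $\alpha=p^*[\omega]-\sum c_iE_i$ has positive square and is positive on $[\tilde\omega]$ and on each $E_i$. By the proof of Theorem B, it satisfies the hypotheses of Theorem 4.2.

Choose small closed neighbourhoods of the $E_i$ containing no other compact holomorphic curves. By (F2), there are regular structures $J'$ arbitrarily close to the complex structure and equal to it on these neighbourhoods. Theorem 4.2 gives a closed form $\omega'\in\alpha$ taming such a $J'$.

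Every form on the segment from $\tilde\omega$ to $\omega'$ tames $J'$. So it is symplectic and restricts positively to each $E_i$. The criterion gives the embedding. ∎

## References

[BGV] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators*, Springer, 1992.

[Bi] P. Biran, *Symplectic packing in dimension 4*, Geom. Funct. Anal. 7 (1997).

[Bu] O. Buse, *Negative inflation and stability in symplectomorphism groups of ruled surfaces*, J. Symplectic Geom. 9 (2011).

[DL] J. Dorfmeister, T.-J. Li, *Symplectic classes on elliptic surfaces with positive Euler number*, arXiv:2507.20940.

[EV] M. Entov, M. Verbitsky, *Unobstructed symplectic packing for tori and hyperkähler manifolds*, arXiv:1412.7183.

[H] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[Le] M. Lejmi, *Strictly nearly Kähler 6-manifolds are not compatible with symplectic forms*, C. R. Math. Acad. Sci. Paris 343 (2006).

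[Li] T.-J. Li, *The space of symplectic structures on closed 4-manifolds*, arXiv:0805.2931.

[LiN] T.-J. Li, S. Ning, *The spaces of Kähler and holomorphically tamed symplectic forms on closed 4-manifolds*, arXiv:2607.18778.

[LL] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[LMS] J. Latschev, D. McDuff, F. Schlenk, *The Gromov width of 4-dimensional tori*, Geom. Topol. 17 (2013).

[LN] H. Lange, M. S. Narasimhan, *Maximal subbundles of rank two vector bundles on curves*, Math. Ann. 266 (1983).

[LU] T.-J. Li, M. Usher, *Symplectic forms and surfaces of negative square*, arXiv:math/0601540.

[MO] D. McDuff, E. Opshtein, *Nongeneric J-holomorphic curves and singular inflation*, arXiv:1309.6425.

[MP] D. McDuff, L. Polterovich, *Symplectic packings and algebraic geometry*, Invent. Math. 115 (1994).

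[O] OpenAI, *Taming implies compatibility on four-manifolds*, preprint, 2026, github.com/openai/math.

[RT] T. Rivière, G. Tian, *The singular set of 1-1 integral currents*, Ann. of Math. 169 (2009).

[Si] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.

[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976).

[TWZZ] Q. Tan, H. Wang, J. Zhou, P. Zhu, *On tamed almost complex four manifolds*, arXiv:1712.02948.

[W] C. Wendl, *Holomorphic Curves in Low Dimensions*, Lecture Notes in Math. 2216, Springer, 2018.
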